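# On the first hitting times of all points of an interval for one-dimensional Lévy processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for the closed range of a one-dimensional Lévy process to contain an interval. Neither symmetry nor regularity is assumed. The condition involves only two rearrangements of the Laplace transform of the first hitting time of a point.

## 1. Introduction

One-dimensional Brownian motion hits all points of an interval within a finite time, because its paths are continuous. A symmetric stable process of index between 1 and 2 does the same, because its local time is continuous. Kesten [10] found, however, that the closed range
$$\mathcal R_t=\overline{\{X(t'):0\le t'\le t\}}$$
of a Lévy process can be nowhere dense even when every point is regular for itself. Which Lévy processes have a range containing an interval?

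Pruitt and Taylor [14] treated asymmetric Cauchy processes, Barlow [2] proved a zero–one law, and Mountford and Port [13] settled the case of bounded variation. Continuity of local time, characterised by Barlow and Hawkes [4] and Barlow [3], is sufficient. It is not necessary, as the completely asymmetric Cauchy process shows. For reversible finite Markov chains, Ding, Lee and Peres [6] determined the order of the cover time through the Gaussian free field, but their method needs reversibility. To our knowledge, no criterion covering all processes of unbounded variation has been available.

Theorem 2.1 below gives such a criterion, and so completes the classification. Our starting point is the study of first hitting times of one and two points by Yano, Yano and Yor [16, Section 5]. Two objects play the main roles: (i) the geometric mean of the hitting costs in the two directions, which turns out to be a metric; (ii) a branching process which counts passages near a point.

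Section 2 states the criterion and gives examples. Section 3 studies the metric. Section 4 reduces the problem to cover times and introduces walks on trees, and Section 5 constructs the trees. Sections 6 and 7 prove the two halves of the theorem.

## 2. The criterion

### 2.1 Two rearrangements

Let $X$ be a real Lévy process starting from $0$, with $E[e^{i\theta X(t)}]=e^{-t\Psi(\theta)}$. Let $T_{\{a\}}=\inf\{t>0:X(t)=a\}$.

We recall the results of Kesten and Bretagnolle (see [5, Chapter II] and [15, Section 43]). If $\int\operatorname{Re}(1+\Psi)^{-1}d\theta=\infty$, almost every point is almost surely avoided. Then $\mathcal R_t$ is Lebesgue-null, hence nowhere dense. In view of [13], the only remaining case is the following, which we assume throughout:

**(A)** $X$ has unbounded variation and $\int\operatorname{Re}(1+\Psi(\theta))^{-1}d\theta<\infty$.

Under (A), the origin is regular for itself and the 1-resolvent has a continuous positive density $g$. Moreover,
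$$h(a):=1-E[e^{-T_{\{a\}}}]=1-g(a)/g(0).$$
The function $h$ is continuous, vanishes only at $0$, and tends to $1$ at infinity. It is subadditive by the strong Markov property. Write $h(x,y)=h(y-x)$ and
$$\underline h(a)=h(a)\wedge h(-a),\qquad \overline h(a)=h(a)\vee h(-a).$$
With $|\cdot|$ denoting Lebesgue measure, set, for $u\ge1$,
$$s_*(u)=\inf\{b:|\{\underline h\le b\}|\ge e^{-u}\},\qquad \delta_*(u)=\inf\{b:|\{\overline h\le b\}|\ge e^{-u}\}.$$
These functions are positive, continuous and non-increasing, and tend to $0$.

Fix continuous non-increasing functions $s\le\delta$ on $[1,\infty)$ with $s\asymp s_*$ and $\delta\asymp\delta_*$. The rearrangements themselves will do. Constants $c,C$, and those in $\asymp$, depend only on $X$ and on this choice. Put
$$\lambda(u)=\log\frac{\delta(u)}{s(u)},\qquad w(u)=u-\lambda(u),\qquad \varphi(\xi)=\sqrt\xi+\xi.$$

### 2.2 Statement

For $\nu>0$, define a non-decreasing function $N_\nu$ by $N_\nu(1)=\nu$ and
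$$N_\nu(u)=N_\nu(2^j)\max\Big\{1,\ \frac{\delta(2^j)}{\delta(u)}\,e^{-\varphi(2^j/N_\nu(2^j))}\Big\},\qquad 2^j\le u\le2^{j+1}.\tag{2.1}$$
Call a sequence $1\le\alpha_1\le\dots\le\alpha_n$ *admissible* if
$$n\log\frac{\delta(\alpha_1)}{\delta(u)}+\sum_{i:\,\alpha_i\le u}\big(1+\lambda(\alpha_i)\big)\le u\qquad\text{for all }u\in[\alpha_1,\alpha_n].\tag{2.2}$$

**Theorem 2.1.** *Suppose that (A) holds.*

(i) *If there is $\nu>0$ such that every admissible sequence satisfies $n<N_\nu(\alpha_1)$, then, almost surely, $\mathcal R_t$ contains an interval for all large $t$.*

(ii) *Otherwise, almost surely, $\mathcal R_t$ is nowhere dense for all $t$.*

In particular, two processes with comparable rearrangements belong to the same case.

**Remark 2.2.** Here is an informal reading, not used in the proofs. A neighbourhood of measure $e^{-u}$ is crossed in several passages. Each passage carries local time of order $\delta(u)$ and misses a given point with probability of order $e^{-\lambda(u)}$. By choosing among $e^u$ neighbourhoods, one can keep the number of passages down to $N_\nu(u)$. An admissible sequence is a schedule for making $n$ passages miss the same point.

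We postpone the proof and first work out two cases. We shall often use
$$\xi\le\varphi(\xi)\wedge\varphi(\xi)^2\le4\xi,\qquad \sum_{j\ge0}\varphi(\varepsilon2^{-j}\xi)\le4\sqrt\varepsilon\,\varphi(\xi)\quad(0<\varepsilon\le1).\tag{2.3}$$

### 2.3 The cases of balanced and Cauchy-type processes

**Example 2.3.** Suppose that $h(a)\asymp h(-a)$, as for symmetric processes. Then the range contains an interval if and only if
$$\sum_j\sqrt{2^j\delta(2^j)}<\infty.$$
This is the condition of [3, 4] for continuity of local time, so it is sufficient.

For necessity, take $s=\delta$. The value $2^j$ repeated $2^j$ times is admissible, so in case (i) we have $N_\nu(2^j)>2^j$ for all $j$. The sequence $\ell_j=N_\nu(2^j)\delta(2^j)$ is non-increasing. At each step where $N_\nu$ increases, (2.1) gives
$$\sqrt{\ell_{j+1}}\le\sqrt{\ell_j}-\tfrac14\sqrt{2^j\delta(2^j)}.$$
A run of steps where $N_\nu$ is constant is finite, and by (2.3) $\delta$ changes over it by a factor at most $e^8$. The terms of the series along such a run therefore sum to at most a constant times the next term. Hence the series converges.

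**Example 2.4.** Suppose that we may take $\delta(u)=1/u$, as for asymmetric Cauchy processes. Then the range is nowhere dense if and only if
$$\limsup_{u\to\infty}w(u)/\log u=\infty.$$
Indeed, (2.1) gives $2^{-j}N_\nu(2^j)\to0$, so $N_\nu$ is eventually constant. Thus case (ii) means that admissible sequences can be arbitrarily long.

If the upper limit is infinite, choose $n\le\alpha_1<\alpha_2<\cdots$ successively with $w(\alpha_i)\ge n\log\alpha_i+n+\sum_{j<i}\lambda(\alpha_j)$. The first $n$ terms are admissible. If instead $w(u)\le C(1+\log u)$, then for $n\ge C\vee2$ condition (2.2) at $\alpha_n$ gives $n\le2C(1+\log\alpha_1)-\alpha_1$, which is bounded.

## 3. Preliminaries: a metric arising from first hitting times of two points

Define $d(a)=\sqrt{h(a)h(-a)}$ and $d(x,y)=d(y-x)$.

**Lemma 3.1.** *For $a\ne0$ and $b\in\mathbb R$,*
$$h(a+b)\ge h(a)\Big(1-\frac{d(b)}{d(a)}\Big).\tag{3.1}$$
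*Consequently, $d$ is a metric, and*
$$\tfrac12h(a)\le h(a+b)\le2h(a)\qquad\text{if }d(b)\le d(a)/3.\tag{3.2}$$

*Proof.* We decompose at the first hitting time of two points, as in [16, Section 5.3]. Put
$$p=E[e^{-T_{\{b\}}};T_{\{b\}}<T_{\{a+b\}}],\qquad p'=E[e^{-T_{\{a+b\}}};T_{\{a+b\}}<T_{\{b\}}],$$
and $p_0=1-p-p'\ge0$. Then $h(a+b)=p_0+p\,h(a)$ and $h(b)=p_0+p'h(-a)$. Since $h\le1$,
$$\frac{h(a+b)}{h(a)}+\frac{h(b)}{h(-a)}\ge1.\tag{3.3}$$
By subadditivity, (3.3) also holds with $h(-b)/h(a)$ as its second term. The product of these two second terms is $d(b)^2/d(a)^2$, and (3.1) follows.

When $d(b)\le d(a)$, multiply (3.1) by the same inequality for $(-a,-b)$. This gives $d(a+b)\ge d(a)-d(b)$, which is the triangle inequality. Applying (3.1) to $(a,b)$ and to $(a+b,-b)$ gives (3.2). ∎

For $0<r<1$, let $B(x,r)$ be the closed $d$-ball and $B(r)=B(0,r)$. Put
$$v(r)=|B(r)|,\qquad U(r)=\log\frac1{v(r)},\qquad \sigma(r)=\max_{B(r)}\underline h,\qquad \Delta(r)=\max_{B(r)}\overline h.$$

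**Lemma 3.2.** *We have $r^2\le\sigma(r)\Delta(r)\le81r^2$, and*
$$\underline h(b)\ge\sigma(r)/81,\qquad \overline h(b)\ge\Delta(r)/81\qquad\text{if }d(b)\ge r.\tag{3.4}$$
*If $r$ is multiplied by $k\ge1$, then $\sigma$ and $\Delta$ are multiplied by at most $81k^2$.*

*Proof.* Suppose that $0<d(b)\le d(a)/3$. By (3.2), $h(\pm b)\le h(a\pm b)+h(-a)\le3\overline h(a)$. By (3.3) with $a$ and $b$ exchanged, $\underline h(b)\le h(a+b)+h(a)\le3h(a)$. The same holds for $-a$, so $\underline h(b)\le3\underline h(a)$.

Choosing $a$ with $d(a)=3r$ gives $\sigma(r)\Delta(r)\le81r^2$ for $r<1/3$. For $r\ge1/3$ this bound is trivial. The other assertions follow from $\underline h\,\overline h=d^2$ and the monotonicity of $\sigma$ and $\Delta$. ∎

Let $r(u)=\inf\{r:v(r)\ge e^{-u}\}$. Since $v$ is strictly increasing, $r(U(r))=r$. By Lemma 3.2,
$$s(u)\asymp\sigma(r(u)),\qquad \delta(u)\asymp\Delta(r(u)).\tag{3.5}$$
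Fix $r_0<1/4$ so small that $U(4r_0)\ge1$ and $h\le1/2$ on $B(r_0)$. Put $B_0=B(r_0/2)$. For $r\le4r_0$, let
$$W(r)=\max\{w(u):1\le u\le U(r)\}.$$

**Lemma 3.3.** *For $u\le u'$,*
$$w(u')\ge w(u)+\log\frac{\delta(u)}{\delta(u')}-C.\tag{3.6}$$
*Hence $w\to\infty$ and $|W(r)-w(U(r))|\le C$. For $r'\le r$,*
$$U(r')-U(r)\le W(r')-W(r)+2\log(r/r')+C.\tag{3.7}$$
*If moreover $W(r')\le W(r)+1$, then*
$$\Delta(r')\asymp\Delta(r),\qquad \sigma(r')/v(r')\asymp\sigma(r)/v(r).\tag{3.8}$$

*Proof.* The compact sets $F_b=\{h\le b\}$ satisfy $F_b+F_{b'}\subset F_{b+b'}$. The Brunn–Minkowski inequality on the line gives $|F_{2nb}|\ge2n|F_b|$. Since $\{\underline h\le b\}=F_b\cup(-F_b)$, we obtain $s_*(u)\le4e^{u'-u}s_*(u')$.

Thus both terms of $w(u)=\log(e^us(u))+\log(1/\delta(u))$ are non-decreasing up to an additive constant. This gives (3.6) and, with (3.5), also (3.8). Finally, (3.7) follows from $u=w(u)+\lambda(u)$, (3.5) and Lemma 3.2. ∎

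## 4. Discussions from the viewpoint of cover times

### 4.1 Reduction to finite sets

Run independent copies of $X$ one after another. Each starts at $0$ and is killed at an independent standard exponential time; call it a *life*. For a finite set $V$, let $\mathcal C(V)$ be the number of lives completed before all points of $V$ have been hit.

Starting from $x$, the mean number of lives completed before $y$ is hit equals
$$H(x,y)=\frac{h(x,y)}{1-h(y)}.$$
On $B_0$ we have $h\le H\le2h$.

**Lemma 4.1.** *If $E[\mathcal C(V)]$ is bounded over finite $V\subset B_0$, the conclusion of Theorem 2.1 (i) holds. Otherwise the conclusion of (ii) holds.*

*Proof.* In the bounded case, finitely many lives cover a countable dense subset of an interval, by monotone convergence. One of their closed ranges then has an interior point. So $\mathcal R_t$ has an interior point with positive probability for some $t$. Independence of increments gives the conclusion of (i).

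Conversely, suppose that the conclusion of (ii) fails. Then $p=P(I\subset\mathcal R_t)>0$ for some $t$ and some open interval $I$. For fixed $y$, quasi-left-continuity shows that $y\in\mathcal R_t$ implies $T_{\{y\}}\le t$ almost surely. Hence a single life covers any given finite subset of $z+I$ with probability at least $(1-h(z))pe^{-t}$. Finitely many such translates cover $B_0$, so $E[\mathcal C(V)]$ is bounded. ∎

### 4.2 Walks on trees

Counting crossings by branching processes is a familiar approach to covering trees; see Aldous [1]. We need a directed version.

Take a rooted tree with ordered children and all leaves at level $m$. Let $M_k$ be the number of vertices at level $k$, and let $\prec$ be the lexicographic order of the leaves. Two leaves are *separated at level $k$* if their ancestors first differ at that level. Take numbers
$$s_1\ge\dots\ge s_{m+1}\ge0,\qquad \delta_1\ge\dots\ge\delta_{m+1}>0,\qquad s_1\le\delta_1,$$
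and put $e_k=s_k-s_{k+1}$.

A *passage* through a leaf is a visit to it. A passage through a vertex of level $k-1$ treats the children in order and makes an independent number of passages through each. This number is
$$\begin{cases}0&\text{with probability }e_k/(e_k+\delta_k),\\ \text{geometric on }\{1,2,\dots\}\text{ with mean }(e_k+\delta_k)/\delta_{k+1}&\text{otherwise.}\end{cases}\tag{4.1}$$
Its mean is $\delta_k/\delta_{k+1}$. The *tree walk* consists of successive independent passages through the root. It is Markov at its visits to leaves, by the lack of memory of geometric laws. Let $\mathcal C'$ be the number of root passages completed before all leaves have been visited.

**Lemma 4.2.** *If $x,y$ are separated at level $k$, the mean number of root passages completed between a visit to $x$ and the next visit to $y$ is*
$$H'(x,y)=\big(s_k-s_{m+1}+\delta_k1_{\{x\succ y\}}\big)/\delta_1.\tag{4.2}$$

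*Proof.* A passage through the level-$i$ ancestor of $y$ gives on average $\delta_{i+1}/\delta_{m+1}$ visits to $y$. So the mean number of visits to $y$ in the rest of the current root passage is
$$\frac1{\delta_{m+1}}\Big\{\sum_{i<k}(e_i+\delta_i-\delta_{i+1})+\delta_k1_{\{x\prec y\}}\Big\}.$$
Starting at $y$, and counting the current visit, the mean is $D/\delta_{m+1}$, where $D=s_1+\delta_1-s_{m+1}$. Hence the current root passage misses $y$ from now on with probability $(s_k-s_{m+1}+\delta_k1_{\{x\succ y\}})/D$. A fresh root passage hits $y$ with probability $\delta_1/D$. ∎

**Lemma 4.3.** *Let the leaves be the points of a finite set $V\subset B_0$, and let $A>0$.*

(i) *If $H'\le Ah$ off the diagonal, then $E[\mathcal C']\le AE[\mathcal C(V)]+1$.*

(ii) *If $h(x,y)\le AH'(x,y)+f(y)-f(x)$ for $x\ne y$, then $E[\mathcal C(V)]\le2AE[\mathcal C']+1+4\max|f|$.*

*Proof.* We run the argument of Matthews [12] in both directions. Reverse the order of all children. This transposes $H'$ and leaves the law of $\mathcal C'$ unchanged. Run the lives and the reversed walk independently, and let each order $V$ by first visits.

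Let $y_0,\dots,y_q$ be the points which no other point follows in both orders. List them in the order of the lives, which is the reverse of their order for the walk.

Condition on the walk. Then $y_0$ is its last point, and $y_{i+1}$ is its last point among those which the lives have not yet hit on reaching $y_i$. The strong Markov property gives
$$E[\mathcal C(V)]=\varepsilon+E\sum_{i=1}^qH(y_{i-1},y_i).$$
Conditioning on the lives instead gives
$$E[\mathcal C']=\varepsilon'+E\sum_{i=1}^qH'(y_{i-1},y_i).$$
Here $\varepsilon,\varepsilon'\in[0,1]$ are the mean costs of reaching the first target. Both assertions follow, since the increments of $f$ telescope. ∎

## 5. Trees associated with the process

### 5.1 A tree with smaller hitting costs

The following construction refines the separated trees used in lower bounds for Gaussian processes, which go back to Fernique [7].

**Proposition 5.1.** *Let $1\le u_1\le\dots\le u_m$. There is an ordered tree of depth $m$ with the following properties. Its leaves are distinct points of $B_0$, vertices of the same level have equally many children, and*
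$$\log M_k\ge u_k-\tfrac14w(u_k)-Ck.\tag{5.1}$$
*Leaves separated at level $k$ satisfy $h(x,y)\ge c\{s(u_k)+\delta(u_k)1_{\{x\succ y\}}\}$.*

*Proof.* **The radii.** Put $R_j=10^{-8j}r_0/4$ for $j\ge0$. Choose $\rho_j$ among the four numbers $100^{-i}R_j$, $0\le i\le3$, so that
$$W(\rho_j/100)-W(\rho_j)\le\tfrac14\{W(R_{j+1})-W(R_j)\}.\tag{5.2}$$
Let $j(k)$ be the first $j$ with $\rho_j<r(u_k)$, and put $j(0)=-1$. Then $\rho_{j(k)}\asymp r(u_k)$ and $U(\rho_{j(k)})\ge u_k$.

Let $j'(k)$ be the first $j\le j(k)$ with $\sigma(\rho_j)\le\Delta(\rho_{j(k)})/200$. If there is none, put $j'(k)=j(k)$. Lemma 3.2 gives, in either case,
$$\sigma(\rho_{j'(k)})\ge c\,\Delta(\rho_{j(k)}).\tag{5.3}$$
Call *cuts* all the indices $j(k)$, $k\ge1$, together with those $j'(k)$ which exceed $j(k-1)$. At most $2k$ cuts are less than or equal to $j(k)$.

**The points.** For a cut $j$ with preceding cut $j^-$, let $D_j$ be a maximal subset of $B(\rho_{j^-}/100)$ with mutual distances greater than $\rho_j$. For the first cut, use the ball $B(R_0)$ instead. By maximality, $\#D_j$ is at least the volume of this ball divided by $v(\rho_j)$.

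The leaves are the sums of one element from each $D_j$. The level-$k$ vertices are the partial sums up to the cut $j(k)$. By (3.7) and (5.2),
$$\log M_k\ge U(\rho_{j(k)})-\tfrac14W(\rho_{j(k)})-Ck\ge\tfrac34u_k+\tfrac14\lambda(u_k)-Ck,$$
which is (5.1).

**The order.** The terms after the cut $j$ sum to a point of $B(\rho_j/99)$. By (3.2), the cost between two leaves first differing at $j$ is at least half the cost between the corresponding points of $D_j$. Suppose that $j(k-1)<j\le j(k)$. By (3.4) and (3.5), both directions cost at least $cs(u_k)$.

If $j\le j'(k)$, both directions cost at least $c\delta(u_k)$ by (5.3), and any order on $D_j$ will do.

Otherwise $j=j(k)$ and $j^-\ge j'(k)$. For each pair in $D_j$, one direction then costs at most $\Delta(\rho_j)/200$ and the other at least $\Delta(\rho_j)/81$. By subadditivity the cheap directions contain no 3-cycle, so they define a linear order on $D_j$. Ordering the leaves lexicographically finishes the proof. ∎

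### 5.2 A tree with larger hitting costs

Write $\bar w=1+\max(w,0)$.

**Proposition 5.2.** *There is a sequence $1=u_1\le u_2\le\cdots\to\infty$ with*
$$\delta(u_k)\le C\delta(u_{k+1}),\qquad k\le C\bar w(u_k),\tag{5.4}$$
*which has the following property. Every finite $V\subset B_0$ has nested partitions, eventually into singletons, which form an ordered tree with $M_1=1$ and*
$$\log M_k\le u_k+C\bar w(u_k).\tag{5.5}$$
*Moreover, there is $f:V\to[0,C]$ such that points separated at level $k$ satisfy*
$$h(x,y)\le C\{s(u_k)+\delta(u_k)1_{\{x\succ y\}}\}+f(y)-f(x).\tag{5.6}$$

*Proof.* **The radii.** Call $j\ge0$ a *jump* if $j=0$ or if $\lfloor W(2^{-j}r_0)\rfloor>\lfloor W(2^{1-j}r_0)\rfloor$. Fix a large integer $\Gamma$. Let $r_0=\rho_1>\rho_2>\cdots$ be the radii $2^{-j}r_0$ for which $j\ge0$ is within $\Gamma$ of a jump. Put $u_k=U(\rho_k/4)$ for $k\ge2$.

A step $(\rho,\rho')=(\rho_{k-1},\rho_k)$ is *short* if $\rho'=\rho/2$, and *long* otherwise. For a long step, $\lfloor W\rfloor$ is constant on $[\rho'/4,2^\Gamma\rho]$, so (3.8) holds there. With Lemma 3.2, this gives
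$$\sigma(4\rho)\le C4^{-\Gamma}\sigma(2^\Gamma\rho),\qquad \sigma(2^\Gamma\rho)\le C\Delta(\rho'),$$
where $C$ does not depend on $\Gamma$. We can therefore fix $\Gamma$ so that every long step satisfies
$$\sigma(4\rho)\le\Delta(\rho')/400,\tag{5.7}$$
and so that $\sigma(\rho)$ at least halves from one long step to the next. Every step has $\Delta(\rho)\le C\Delta(\rho')$. This, and counting the jumps, gives (5.4).

**One step.** Let $A$ be a cell of diameter at most $\rho$. We split it into at most $3v(2\rho)/v(\rho'/4)$ ordered cells of diameter at most $\rho'$.

If (5.7) fails, the step is short and $\Delta(\rho)\le C\sigma(\rho')$. Assign each point to a nearest point of a maximal $\rho'/2$-separated subset of $A$, and order the cells arbitrarily. All costs are at most $C\sigma(\rho')$.

Suppose now that (5.7) holds. Let $\omega(a)$ equal $1$, $1/2$ or $0$ according as $h(a)$ is less than, equal to or greater than $h(-a)$. Fix $x_0\in A$ and put
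$$\Phi(x)=\int_{B(x_0,2\rho)}\omega(x-z)\,dz.$$
For $x,y\in A$, write $p=d(x,y)\vee\rho'$. We claim that
$$\omega(y-z)>\omega(x-z)\text{ for some }z\in B(x_0,2\rho)\quad\Longrightarrow\quad h(x,y)\le2\sigma(4p).\tag{5.8}$$
Such a point $z$ has $h(x,z)\le h(z,x)$ and $h(z,y)\le h(y,z)$. If $d(x,z)>3p$, then (3.2) gives
$$h(z,x)\le2h(z,y)\le2h(y,z)\le4h(x,z)\le4\sigma(3\rho),$$
contrary to (3.4) and (5.7). Hence $d(x,z)\le3p$, and (5.8) follows by subadditivity.

Next we claim that
$$|\Phi(x)-\Phi(y)|\ge\tfrac12v(p/3)\qquad\text{if }d(x,y)\ge\rho'.\tag{5.9}$$
Name the points so that $h(x,y)\ge h(y,x)$. Then $h(x,y)>4\sigma(4\rho)$, so $\omega(x-z)\ge\omega(y-z)$ throughout $B(x_0,2\rho)$, by (5.8). On $B(y,p/3)$, (3.2) gives $h(z,x)<h(x,z)$, so $\omega(x-z)=1$ there. On the same ball $\omega(y-z)$ has average $1/2$. This proves (5.9).

Put $\kappa=v(\rho'/3)/2$ and take the cells
$$A_i=\{x\in A:i\kappa\le\Phi(x)<(i+1)\kappa\},$$
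ordered by $i$. By (5.9) their diameters are at most $\rho'$, and their number is as required. Let $x\in A_i$ and $y\in A_{i'}$ with $i<i'$. By (5.8), $h(x,y)\le2\sigma(4p)$. This is at most $C\sigma(\rho')$ if the step is short or if $d(x,y)<\rho'$.

In the remaining case the step is long. With $\Lambda=\sigma(\rho)/v(\rho)$, (3.8) and (5.9) give
$$h(x,y)\le C\Lambda v(p/3)\le C_1\Lambda\kappa(i'-i).$$
For a long step, put $f_A=C_1\Lambda\kappa i$ on $A_i$, and $f_A=0$ outside $A$. Then $0\le f_A\le C\sigma(\rho)$ by (3.8). For a short step, put $f_A=0$. In all cases, points in different subcells satisfy
$$h(x,y)\le C\{\sigma(\rho')+\Delta(\rho')1_{\{x\succ y\}}\}+f_A(y)-f_A(x).$$

**Conclusion.** Start from the single cell $V$, and let $f$ be the sum of all the $f_A$. For points separated at level $k$, earlier steps contribute equally to $f(x)$ and $f(y)$. Later steps contribute at most $C\sigma(\rho_k)$, by geometric decay. This proves (5.6) and the bound on $f$. Finally,
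$$\log M_k\le U(\rho_k/4)+\sum_{1<i<k}\{U(\rho_i/4)-U(2\rho_i)\}+k\log3.$$
The intervals $[\rho_i/4,2\rho_i]$ have bounded overlap, so (3.7) and (5.4) give (5.5). ∎

## 6. The case of a nowhere dense range

We need the following estimate, which is proved in the Appendix.

**Lemma 6.1.** *Let $Y$ be a sum of $P\ge1$ independent geometric variables on $\{1,2,\dots\}$ with mean $\mu\ge2$. For $y\ge0$, the event $\{Y\le P\max(1,\mu e^{-y})\}$ has probability at least $\exp\{-CP(y\wedge y^2)-C\}$.*

*Proof of Theorem 2.1 (ii).* Let $L$ be a large integer, to be fixed independently of $\nu$. Take $\nu\ge2L$, write $N=N_\nu$, and choose an admissible sequence with $n\ge N(\alpha_1)$.

We define scales $u_k$, parameters $s_k,\delta_k$ and integers $P_k$. Let $\pi_k$ be the probability that $P_k$ independent variables with law (4.1) sum to at most $P_{k+1}$. Put $\Pi_k=\pi_1\cdots\pi_k$.

**Step 1: levels before $\alpha_1$.** Put $t_j=2^j\wedge\alpha_1$ and $j_1=0$. Let $j_{k+1}$ be the first $j$ with $\delta(t_j)\le\delta(t_{j_k})/2$. Suppose that it exists exactly for $k\le p$. Set
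$$\delta_k=\delta(t_{j_k}),\quad P_k=\lfloor N(t_{j_k})/(2L)\rfloor\quad(k\le p+1),$$
$$u_k=2^{j_{k+1}-1},\quad e_k=0\quad(k\le p).$$
Then $\delta_k\le2\delta(u_k)$ for $k\le p$, and $\delta(\alpha_1)\le\delta_{p+1}\le2\delta(\alpha_1)$. By (2.1) and (2.3),
$$N(t_{j_{k+1}})\ge N(t_{j_k})\max\Big\{1,\ \frac{\delta_k}{\delta_{k+1}}e^{-4\varphi(u_k/N(t_{j_k}))}\Big\}.$$
Lemma 6.1 gives
$$-\log\pi_k\le Cu_k/L+C\qquad(k\le p).\tag{6.1}$$

**Step 2: levels after $\alpha_1$.** Write $P=P_{p+1}$, so that $1\le P\le n/(2L)$. Split $\alpha_2,\dots,\alpha_{PL+1}$ into $P$ consecutive batches of length $L$. Let $\beta_j$ minimise $\lambda$ in the $j$th batch. Add two kinds of level, arranged by increasing scale and ending with the level at $\beta_P$.

- A *holding level* is placed at each scale not exceeding $\beta_P$ where $\delta$ first equals $2^{-i}\delta(\alpha_1)$ for some $i\ge1$. There we set $e_k=0$, $\delta_{k+1}=\delta_k/2$ and $P_{k+1}=P_k$.
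- A *killing level* is placed at each $\beta_j$. There we set $e_k=s(\beta_j)/P$, $\delta_{k+1}=\delta_k$ and $P_{k+1}=P_k-1$.

Let $m$ be the total number of levels, and put $s_{m+1}=0$. Then $P_{m+1}=0$, and at every level
$$s_k\le s(u_k),\qquad \delta(u_k)\le\delta_k\le4\delta(u_k).\tag{6.2}$$

At a holding level, $\pi_k\ge2^{-P}$. At the $j$th killing level, (4.1) takes the value $0$ with probability at least $e^{-\lambda(\beta_j)}/(8P)$. It takes the value $1$ with probability at least $(1+1/P)^{-2}$. Hence
$$\pi_k\ge c\,\frac{P-j+1}{P}\,e^{-\lambda(\beta_j)}.\tag{6.3}$$
Note also that $\prod_{i\le j}(P-i+1)/P\ge j!/j^j\ge e^{-j}$.

**Step 3: counting.** Take the tree of Proposition 5.1 for these scales. We claim that, for large $L$,
$$\log(M_k\Pi_k)\ge k-C\qquad(1\le k\le m).\tag{6.4}$$
For $k\le p$ this follows from (5.1), (6.1) and the bounds $w(u_k)\le u_k$ and $u_k\ge2^{k-1}$.

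Let $k>p$ and $u=u_k$. Suppose that the first $k$ levels include $j$ killing levels and $j'$ holding levels. Put $\lambda^*=\lambda(\beta_j)$, or $\lambda^*=0$ if $j=0$, and let $\Theta=u-\lambda^*$. Admissibility gives
$$n\log\frac{\delta(\alpha_1)}{\delta(u)}+L\sum_{i<j}\big(1+\lambda(\beta_i)\big)+\lambda(\alpha_1)\le\Theta.\tag{6.5}$$
We have
$$w(u)\le2\Theta,\qquad \alpha_1\le2\Theta+C.$$
For $j=0$ these bounds are clear. For $j\ge1$, the first follows from (6.5) and $\lambda(u)\ge\lambda^*-\log(\delta(\beta_j)/\delta(u))$. For the second, (6.5) and (3.6) give
$$\alpha_1=\lambda(\alpha_1)+w(\alpha_1)\le\Theta+w(\beta_j)+C\le2\Theta+C.$$

Since $j'\log2\le\log(\delta(\alpha_1)/\delta(u))$, the estimates above yield
$$k\le C\Theta/L+C\log(2+\Theta),$$
$$-\log\Pi_k\le\lambda^*+C\Theta/L+Ck,$$
$$\log M_k\ge\lambda^*+\Theta/2-Ck.$$
These imply (6.4) once $L$ is large enough.

**Step 4: an unvisited leaf.** Attach to each vertex of level $k$ an independent sequence of independent variables with law (4.1). Use it to generate the passages through that vertex. Call the vertex *open* if the first $P_k$ variables sum to at most $P_{k+1}$. A leaf whose whole ancestral line is open is missed by the first $P_1$ root passages.

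Let $Y$ count these leaves. We use the usual second moment bound on trees (see Lyons [11]). Sorting pairs of leaves by their last common ancestor gives
$$E[Y^2]\le(E[Y])^2\Big(1+\sum_{k=1}^m\frac1{M_k\Pi_k}\Big)\le C(E[Y])^2.$$
Hence $Y>0$ with probability at least $c$, and $E[\mathcal C']\ge c\lfloor\nu/(2L)\rfloor$.

Since $\delta_1=\delta(1)$, Proposition 5.1, (4.2) and (6.2) give $H'\le Ch$. As $\nu$ is arbitrary, Lemma 4.3 (i) shows that $E[\mathcal C(V)]$ is unbounded. Lemma 4.1 completes the proof. ∎

## 7. The case where the range contains an interval

### 7.1 A birth-and-death process

Let $(Z(u))_{u\ge1}$ be the linear birth-and-death process in which each individual dies at rate $-ds(u)/\delta(u)$ and gives birth at rate $-(ds(u)+d\delta(u))/\delta(u)$. By Kendall's formula [9], the progeny of one individual from time $u_k$ to time $u_{k+1}$ has law (4.1), with $s_k=s(u_k)$ and $\delta_k=\delta(u_k)$.

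Start from a large integer $Z(1)=z_0\ge11$, and put
$$\ell(u)=Z(u)\delta(u),\qquad Z^*(u)=\max_{u'\le u}Z(u'),\qquad \tau=\inf\{u:Z(u)\le Z^*(u)/2\}.$$
The process $\ell$ is a martingale.

**Lemma 7.1.** *Let $S$ be a stopping time and let $y>0$ be $\mathcal F_S$-measurable. On $\{S\le\tau\}$,*
$$P\big(\ell(u)\le e^{-y}\ell(S)\text{ for some }u\in[S,\tau]\,\big|\,\mathcal F_S\big)\le e^{-cZ^*(S)(y\wedge y^2)}.$$

*Proof.* We may assume that $S<\tau$. Each individual alive at $S$ contributes $\delta(S)\xi$ to $\ell(u)$, where $\xi\ge0$ has mean $1$. By (4.1) and $s\le\delta$, we have $E[\xi^2]\le4$. Hence $E[e^{-\theta(\xi-1)}]\le e^{2\theta^2}$ for $\theta>0$. Doob's inequality gives
$$P\Big(\inf_{u\ge S}\ell(u)\le(1-b)\ell(S)\,\Big|\,\mathcal F_S\Big)\le e^{-Z(S)b^2/8}.$$
This proves the assertion for $y\le2$.

For $y>2$, apply the bound at the successive times when $\ell$ has fallen by a further factor $e$. Up to $\tau$, a jump divides $\ell$ by at most $2$. So at least $\lfloor y/2\rfloor$ such falls are needed, and each begins with more than $Z^*(S)/2$ individuals. ∎

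For an integer $z\ge z_0$, let $S_z$ be the first hitting time of $z$ by $Z$, and let $\tau_z=\tau\wedge S_{z+1}$. On $\{S_z<\tau\}$, put
$$J_z(u)=z+z\log\frac{\delta(S_z)}{\delta(u)}+\sum_{\text{death times }\theta\in(S_z,u]}\lambda(\theta).$$
Call a death time $\theta\in(S_z,\tau_z]$ *late* if $Z\le3z/4$ somewhere in $[S_z,\theta)$. Let $(u_k)$ be the sequence of Proposition 5.2.

**Lemma 7.2.** *Let $k\le k'$ and $a>0$. Consider the event that there are a late death $\theta\in[u_k,u_{k+1})$ and a time $u\in[\theta,\tau_z]$ with $u<u_{k'+1}$ such that*
$$I_z(\theta,u):=J_z(\theta-)+z\log\frac{\delta(\theta)}{\delta(u)}\ge a.$$
*Its probability is at most $Cz\,e^{-\lambda(u_k)}e^{-ca}$.*

*Proof.* For $b>0$, let $\zeta_b$ be the first time $u\in[S_z,\tau_z)$ with $J_z(u)\ge b$ and $\min_{[S_z,u]}Z\le3z/4$. We first show that
$$P(\zeta_b<\infty)\le2e^{-cb}.\tag{7.1}$$
Write $G=z+z\log(\delta(S_z)/\delta(\zeta_b))$.

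If $G\ge b/20$, then $\log\ell$ has fallen since $S_z$ by at least $\max\{\log(4/3),\,b/(20z)-1\}$. Lemma 7.1 bounds the probability of this by $e^{-cb}$.

If $G<b/20$, consider the non-negative supermartingale
$$\exp\Big\{\frac12\sum_{\theta\in(S_z,u]}\lambda(\theta)-\int_{S_z}^uZ\,(e^{\lambda/2}-1)\frac{-ds}{\delta}\Big\}.$$
The integral of $-ds/\sqrt{s\delta}$ is at most $3$ over any interval on which $\delta$ at most halves. So at $\zeta_b$ the integral in the exponent is at most $5G$, and the supermartingale exceeds $e^{b/5}$. This proves (7.1).

Given the past at any stopping time from $S_z$ on, the mean number of later deaths in $[u_k,u_{k+1})$ up to $\tau_z$ is at most
$$z\,s(u_k)/\delta(u_{k+1})\le Cze^{-\lambda(u_k)}.\tag{7.2}$$
If $J_z(\theta-)>a/4$, then $\zeta_{a/4}<\theta$, and (7.1) and (7.2) give the required bound.

Otherwise $z\le a/4$ and $z\log(\delta(\theta)/\delta(u))\ge3a/4$. Since $Z(u)\le eZ(\theta)$, we get $\ell(u)\le e^{-a/(2z)}\ell(\theta)$. Apply Lemma 7.1 at each death time $\theta$, and sum using (7.2). ∎

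### 7.2 Proof of Theorem 2.1 (i)

Let $\nu$ be as in the hypothesis, and write $N=N_\nu$. Fix a finite $V\subset B_0$ and take the tree of Proposition 5.2. Let the edge leading to a level-$k$ vertex carry the time interval $[u_k,u_{k+1})$.

Run $Z$ along the tree, with independent continuations at each branching. This reproduces the numbers of passages generated by $z_0$ root passages. We shall choose $z_0$, independently of $V$, so that with probability at least $1/2$ every ray has $\tau=\infty$.

**Step 1: two events.** By (5.5), at most $e^{Cu}$ edges are present at time $u$. Let $K$ be a large constant. By Lemma 7.1, (2.3) and a union bound, with probability at least $3/4$ every ray satisfies
$$\ell(u)\ge\ell(2^j)\,e^{-\varphi(K2^j/Z^*(2^j))}\qquad(2^j\le u\le2^{j+1}\wedge\tau,\ j\ge0).\tag{7.3}$$

Next put $b=u_{k'}-\lambda(u_k)$, and apply Lemma 7.2 with
$$a=K\{b^++\bar w(u_{k'})+\log z\}.$$
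The event in that lemma is determined by a vertex of level $k'$, and
$$M_{k'}e^{-\lambda(u_k)}\le e^{b+C\bar w(u_{k'})}.$$
By (5.4), the sum of the resulting bounds over $z$ and $k\le k'$ is at most $1/4$ for large $K$. We now fix $K$.

Outside these exceptional events, consider any ray, any late death $\theta\in[u_k,u_{k+1})$ and any $u\in[\theta,\tau_z]\cap[u_{k'},u_{k'+1})$. Then $I=I_z(\theta,u)$ is less than $a$. By (5.4),
$$\bar w(u_{k'})\le1+b^++\log\frac{\delta(u_k)}{\delta(u_{k'})}\le b^++C+I/z.$$
Since $I\ge z\ge z_0$, taking $z_0$ large absorbs the terms $C$, $I/z$ and $\log z$. We obtain
$$I_z(\theta,u)\le4K\{u_{k'}-\lambda(u_k)\}.\tag{7.4}$$
From now on we work on the event, of probability at least $1/2$, where (7.3) and (7.4) hold on every ray.

**Step 2: comparison with $N$.** Let $A\ge16K$ and $z_0\ge A\nu$. We claim that
$$Z^*(u)\ge AN(u)\qquad(u\le\tau).\tag{7.5}$$
Suppose that $Z(2^i)\ge AN(2^i)$, which is true for $i=0$. Then (7.5) persists as long as $N$ stays constant.

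Let $j\ge i$ satisfy $N(2^j)=N(2^i)$. Let $u\in[2^j,2^{j+1}\wedge\tau]$ satisfy $N(u)>N(2^j)$. Multiplying the inequalities (7.3) and using (2.3), we get
$$\ell(u)\ge\ell(2^i)e^{-\varphi(2^j/N(2^j))}\ge AN(2^j)\delta(2^j)e^{-\varphi(2^j/N(2^j))}=AN(u)\delta(u).$$
Thus $Z(u)\ge AN(u)$. Taking $u=2^{j+1}$ continues the induction and proves (7.5).

**Step 3: an admissible sequence.** Suppose that some ray has $\tau<\infty$, and let $z=Z^*(\tau)$. Then $\tau_z=\tau$, and there are at least $z/5$ late deaths if $z_0\ge20$.

Let $L$ be a large integer, take $z_0\ge5L$, and put $n=\lfloor z/(5L)\rfloor$. Split the first $nL$ late deaths into consecutive batches of length $L$. Let $\theta_i$ minimise $\lambda$ in the $i$th batch. Let $\alpha_i=u_k$, where $k$ is determined by $\theta_i\in[u_k,u_{k+1})$. By (5.4),
$$\delta(\alpha_i)\le C\delta(\theta_i),\qquad \lambda(\alpha_i)\le\lambda(\theta_i)+C.$$

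Let $u\in[\alpha_1,\alpha_n]$, say $u\in[u_{k'},u_{k'+1})$. Let $i$ be the largest index with $\alpha_i\le u$, and put $u'=\theta_i\vee u_{k'}\le\tau$. The choice of the $\theta_j$, the bound $n\le z/L$ and (7.4) give
$$n\log\frac{\delta(\alpha_1)}{\delta(u)}+i+\sum_{j<i}\lambda(\alpha_j)\le\frac CL\,I_z(\theta_i,u')\le\frac{4CK}L\{u-\lambda(\alpha_i)\}.$$
Fix $L\ge4CK$. Then (2.2) holds, so the sequence is admissible.

Now fix $A\ge\max(16K,10L)$, and then $z_0$ as large as required above. By (7.5),
$$n\ge z/(10L)\ge N(\tau)\ge N(\alpha_1).$$
This contradicts the hypothesis. Hence every ray has $\tau=\infty$.

**Step 4: conclusion.** Truncate the tree at a level $m$ beyond its last branching level, so deep that $s(u_{m+1})\le s(u_k)/2$ at every branching level $k$. We have shown that $z_0$ root passages visit all leaves with probability at least $1/2$. Therefore $E[\mathcal C']\le2z_0$.

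By (4.2), (5.6) and Lemma 4.3 (ii), $E[\mathcal C(V)]$ is bounded independently of $V$. Lemma 4.1 completes the proof. ∎

## 8. Appendix: Proof of Lemma 6.1

We use the standard change of measure for lower bounds on deviations (see [8]). Put
$$\mu'=\max\{1,\mu e^{-y-2/\sqrt P}\},\qquad z=\log(\mu/\mu')\le y+2/\sqrt P.$$
Let $Q$ be the law under which the variables have mean $\mu'$. The event in the lemma has $Q$-probability at least $3/4$. This is trivial if $\mu'=1$. Otherwise it follows from Chebyshev's inequality, since the variance of $Y$ is at most $P\mu'^2$.

The relative entropy per variable is
$$I(\mu')=\log\frac\mu{\mu'}+(\mu'-1)\log\frac{1-1/\mu'}{1-1/\mu}\le z.$$
Moreover, $I(\mu)=I'(\mu)=0$ and $I''(b)=1/(b(b-1))$. Since $\mu\ge2$, this gives $I(\mu')\le Cz^2$ for $z\le1/2$. Hence the total relative entropy is at most
$$CP(z\wedge z^2)\le C'\{P(y\wedge y^2)+1\}.$$
For any event, its $Q$-probability times minus the logarithm of its original probability is at most the relative entropy plus $\log2$. The lemma follows. ∎
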